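\documentclass[12pt]{amsart}
\usepackage{a4wide}
\usepackage{amssymb,amsfonts,amsmath,amsthm}
\usepackage[colorlinks]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}^2}
\newcommand{\N}{\mathcal{N}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\Ric}{\operatorname{Ric}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{con}[thm]{Assumptions}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Collapsing fluids with an exact Kerr exterior]
{Collapse of self gravitating relativistic perfect fluids with an exact Kerr exterior}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
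The subject of this paper is the Einstein--Euler system for an isolated rotating body. We show that the Oppenheimer--Snyder solution has a rotating counterpart for every Kerr black hole. Given $M>0$ and $|a|\leq M$, there is a ball of perfect fluid which collapses through its event horizon, and outside of which the metric is exactly the Kerr metric with these parameters. The fluid may be dust, or a barotropic gas from a class which contains the degenerate neutron gas. The initial data are regular, they are given on $\R^3$, and they lie entirely outside the black hole. In particular, an extremal Kerr black hole can form from an uncharged fluid in finite time, without any gravitational radiation outside the body. The initial hypersurface is close to the event horizon, and we do not describe the earlier history of the body.
\end{abstract}

\maketitle

\section{Introduction}
\label{sec:intro}

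This paper is concerned with the gravitational collapse of a rotating fluid body in an asymptotically flat spacetime.

The unknowns are a metric $g$ of signature $(-,+,+,+)$, the energy density $\rho\geq0$ and a future directed unit timelike vector $u$. They obey the Einstein equations
\begin{equation}
\label{eq:einstein}
R_{\alpha\beta}=8\pi\left((\rho+p)u_\alpha u_\beta+\tfrac12(\rho-p)g_{\alpha\beta}\right)
\end{equation}
and the Euler equations
\begin{equation}
\label{eq:euler}
\nabla_\alpha\left((\rho+p)u^\alpha u^\beta+pg^{\alpha\beta}\right)=0,
\end{equation}
where the pressure is given by an equation of state $p=p(\rho)$. The Euler equations degenerate where the density vanishes. For the polytropic law $p=K\rho^{1+2/N}$ they become regular in terms of the variable
\begin{equation}
\label{eq:makino}
w=\rho^{1/N}
\end{equation}
of Makino \cite{Ma}. By means of this variable Rendall \cite{Re92}, and in much greater generality Brauer and Karp \cite{BK}, proved local existence for isolated bodies whose surface is in free fall.

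A local existence theorem says neither what becomes of the body nor which gravitational fields such bodies produce. Without rotation there is a classical example in which both are known. Oppenheimer and Snyder \cite{OS} found a ball of dust whose exterior is exactly Schwarzschild and whose surface falls freely through the event horizon. Since the discovery of the Kerr metric \cite{Ke} it has been asked whether a fluid can be its source; see \cite{Kr} for the early history. There is no Birkhoff theorem for rotating bodies, and one expects them to radiate while they collapse. The Oppenheimer--Snyder solution was set in rotation to first order in the angular momentum by Kegeles \cite{Kg}, and at second order Cunningham, Price and Moncrief \cite{CPM} found radiation. Bonnor \cite{Bo} gave collapsing dust balls without symmetry which do not radiate, but their exterior is Schwarzschild.

Here we prove that every Kerr black hole, the extremal one included, is the exact exterior of a collapsing fluid ball with a prescribed equation of state. The solution is built backwards in time, in the following steps.
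\begin{enumerate}
\item[1.] We choose the surface of the body in the Kerr spacetime, and we solve the equations sideways from this surface. This gives a thin outer layer of fluid.
\item[2.] We continue the event horizon through the body, and we prescribe characteristic data on it which lead from the outer layer to a spherically symmetric region.
\item[3.] We close the horizon at a regular centre, solve the equations to the past of it, and choose a Cauchy surface.
\end{enumerate}

Each step has its own difficulty. In the first one the surface is timelike for the Einstein equations and characteristic for the Euler equations. In the variable (\ref{eq:makino}) this becomes an analytic Goursat problem.

In the second step the fluid has to supply the whole angular momentum while its density stays positive. We first replace the equations on the horizon by the requirement that the Ricci tensor be positive on vectors tangent to it, and afterwards we restore them by letting the velocity oscillate. For $|a|=M$ no choice of small parameters settles this inequality. It comes down to the comparison of two explicit integrals, see (\ref{eq:integrals}).

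In the third step one meets infinitely many transversal derivatives of the metric. They are dictated by the Kerr end and are singular at the centre. We show that beyond the first order all of them are subcritical with respect to scaling, so that a small dense core absorbs them at once.

The closest earlier work is that of Kehle and Unger, from whom we take the idea of gluing along the event horizon. It rests on the characteristic gluing of Aretakis, Czimek and Rodnianski \cite{ACR}, see also \cite{CR}. In \cite{KU1} they formed extremal Reissner--Nordstr\"om black holes from a charged scalar field in spherical symmetry. In \cite{KU2} they formed Kerr black holes in vacuum for $|a|\ll M$; an earlier construction of this kind is due to Li and Mei \cite{LM}. Numerical evidence for extremal rotating black holes in five dimensions is given in \cite{CGRS}. In these works the solution becomes exactly stationary after some advanced time. Our result covers the full range $|a|\leq M$, and the metric is Kerr everywhere outside the timelike surface of the matter. Among the tools which we borrow are the corrugations of Nash \cite{Na}, Rendall's reduction of a characteristic problem to a Cauchy problem \cite{Re90}, and the idea of Mantoulidis and Schoen \cite{MS} to deform a horizon to a round sphere under a positivity condition.

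The plan of the paper is the following. Section \ref{sec:main} contains the statements. In Section \ref{sec:null} we discuss the equations near a null hypersurface, and in Section \ref{sec:kerr} we prove an inequality for the Kerr horizon. Sections \ref{sec:layer}, \ref{sec:data} and \ref{sec:proof} carry out the three steps. The Goursat problem is solved in the Appendix.

\section{The main results}
\label{sec:main}

We begin with the equations of state which we allow.

\begin{con}
\label{ass:eos}
Either $p=0$, or $p\in C^\infty(0,\infty)$ has the following properties:
\begin{enumerate}
\item[1.] $0<p'<1$;
\item[2.] $p(\rho)=\rho\,\Pi(\rho^{2/N})$ for small $\rho$, where $N$ is a positive integer, $\Pi$ is real analytic near $0$ and $\Pi(0)=0$;
\item[3.] as $\mu\to0$, the functions $p_\mu(\rho)=\mu\,p(\rho/\mu)$ converge in $C^\infty_{\rm loc}(0,\infty)$ to $\sigma^2\rho$, where $0<\sigma<1$.
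\end{enumerate}
For dust we put $N=1$, $\Pi=0$ and $\sigma=0$.
\end{con}

These assumptions hold for the neutron gas of Oppenheimer and Volkoff \cite{OV}, with $N=3$ and $\sigma^2=\frac13$. They also hold for a polytrope with integer $N$, once it is continued causally to high densities. They imply that $\rho\mapsto\rho-p(\rho)$ is a diffeomorphism of $(0,\infty)$.

In ingoing coordinates, and with $q=r^2+a^2\cos^2\theta$, the Kerr metric is
\begin{equation}
\label{eq:kerr}
\begin{split}
\bar g={}&-\Big(1-\frac{2Mr}{q}\Big)d\bar v^2+2\,d\bar v\,dr-\frac{4aMr\sin^2\theta}{q}\,d\bar v\,d\phi-2a\sin^2\theta\,dr\,d\phi\\
&+q\,d\theta^2+\Big(r^2+a^2+\frac{2Mra^2\sin^2\theta}{q}\Big)\sin^2\theta\,d\phi^2 .
\end{split}
\end{equation}
Its event horizon is $r=r_+=M+\sqrt{M^2-a^2}$. We fix a function $t=\bar v-h(r)$ with timelike gradient, such that $h(r)=r-r_+$ near the horizon and $t$ is the Boyer--Lindquist time for large $r$.

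\begin{thm}[Main result]
\label{thm:main}
Let $M>0$, $|a|\leq M$ and $k\geq2$, and let $p$ satisfy Assumptions \ref{ass:eos}. Then there is a solution $(g,\rho,u)$ of (\ref{eq:einstein}) and (\ref{eq:euler}), of class $C^k$ on a closed region $\mathcal{M}\subset\R^4$, with the following properties.
\begin{enumerate}
\item[(a)] $\mathcal{M}$ is bounded in the past by a complete spacelike hypersurface $\Sigma$ which is diffeomorphic to $\R^3$, and in the future by an achronal hypersurface $\mathcal{H}$ which does not meet $\Sigma$. Every past inextendible causal curve in $\mathcal{M}$ reaches $\Sigma$.
\item[(b)] A timelike hypersurface $\mathcal{S}\cong[0,1]\times\Sp$, ruled by flow lines of $u$, runs from $\Sigma$ to $\mathcal{H}$. It divides $\mathcal{M}$ into a bounded part, where $\rho>0$, and an exterior part, where $\rho=0$. The solution is smooth away from $\mathcal{S}$.
\item[(c)] The whole exterior part is isometric to a region of the Kerr spacetime with parameters $(M,a)$. This region contains $\{t\geq0,\ r\geq r_+\}$. In it $\Sigma$ is a level set of $t$, and $\mathcal{H}$ is the horizon $r=r_+$.
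\item[(d)] The causal past of future null infinity is $\mathcal{M}\setminus\mathcal{H}$. In particular, every point of $\Sigma$ is visible from infinity.
\end{enumerate}
\end{thm}

Thus $\Sigma$ carries a ball of fluid and no black hole, and $\mathcal{H}$ is the event horizon of the black hole which forms. We single out the case $|a|=M$, which the heuristics behind the third law of black hole mechanics \cite{BCH,Is} would exclude.

\begin{cor}
For every equation of state as in Assumptions \ref{ass:eos}, there are regular asymptotically flat data on $\R^3$ with compactly supported density, lying outside the black hole region, from which an exactly extremal Kerr black hole forms in finite advanced time.
\end{cor}

\begin{rem}[On the differentiability]
The Makino variable of the solution is also of class $C^k$, and $\mathcal{S}$ is in free fall. So the body is of the kind considered in \cite{Re92,BK}. The number $k$ is arbitrary but finite, because the outer layer is analytic.
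\end{rem}

\begin{rem}[What is not proved]
The hypersurface $\Sigma$ is close to $\mathcal{H}$ inside the body. Hence, unlike Oppenheimer and Snyder, we do not follow the collapse from a state of weak field, and we say nothing about the interior of the black hole. The data are special: the body has a dense core, and its layers move past each other at relativistic speeds.
\end{rem}

The class of equations of state is invariant under a change of the unit of length. After such a change and a reflection we may assume that
\begin{equation}
\label{eq:units}
r_+=1,\qquad 0\leq a\leq1,\qquad M=\tfrac12(1+a^2).
\end{equation}
From now on the parameter in Theorem \ref{thm:main} is denoted by $a_*$.

\section{Hyperbolic systems and null hypersurfaces}
\label{sec:null}

\subsection{The reduced system}
Given a background metric $\hat g$, put $F^\alpha=g^{\mu\nu}(\Gamma^\alpha_{\mu\nu}-\hat\Gamma^\alpha_{\mu\nu})$. The \emph{reduced system} consists of (\ref{eq:euler}) and of (\ref{eq:einstein}) with $R_{\alpha\beta}$ replaced by $R_{\alpha\beta}-\nabla_{(\alpha}F_{\beta)}$. We write it as $\mathcal{P}(U)=0$, where $U=(g,\rho,u)$. For $\rho>0$ it is symmetric hyperbolic if $p'>0$, and hyperbolic in the sense of Leray if $p=0$. We need the following standard facts \cite{FB,CB,Mj}.

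\begin{prop}
\label{prop:std}
Let $U$ be a smooth solution of $\mathcal{P}(U)=e$, and assume in (a) and (b) that $\rho>0$.
\begin{enumerate}
\item[(a)] In the domain of dependence of a spacelike hypersurface, $U$ is determined by its Cauchy data and by the values of $e$ in that domain.
\item[(b)] Let a compact subset of the interior of this domain be given. If the Cauchy data, $e$, $\hat g$ and (when $p\neq0$) the function $p$ are perturbed slightly in $C^\infty$, then the perturbed solution exists on this set and is close to $U$ in $C^\infty$.
\item[(c)] Where $e=0$, the vector $F$ satisfies a linear homogeneous wave equation. If moreover $F=0$ on a spacelike or timelike hypersurface on which the constraint equations hold, then $\nabla F=0$ there.
\end{enumerate}
\end{prop}

\subsection{Data on a null hypersurface}
Let $\N=I\times\Sp$ be a null hypersurface, and let $v\in I$ be a future directed parameter on its generators. In Gaussian null coordinates \cite{MI} we have $\N=\{s=0\}$ and
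\begin{equation}
\label{eq:gnc}
g=2\,dv\,ds+g_{vv}\,dv^2+2g_{vA}\,dv\,d\theta^A+g_{AB}\,d\theta^Ad\theta^B,
\end{equation}
where
\begin{equation*}
g_{vv}=-2\kappa s+O(s^2),\qquad g_{vA}=-2\omega_As+O(s^2),\qquad g_{AB}=\gamma_{AB}+2sY_{AB}+O(s^2).
\end{equation*}
The side $s>0$ is the past of $\N$. We call $(\gamma,\omega,Y,\kappa)$ the \emph{null data} and put $X=\frac12\partial_v\gamma$. Traces, products and covariant derivatives of these tensors refer to $\gamma$, and a circle denotes the trace free symmetric part. The components of the Ricci tensor tangent to $\N$ are (see \cite{MI,GJ})
\begin{subequations}
\label{eq:ricci}
\begin{align}
R_{vv}&=-\partial_v\tr X+\kappa\tr X-|X|^2,\label{eq:Rvv}\\
R_{vA}&=(\partial_v+\tr X)\,\omega_A+(\dv X)_A-\partial_A(\kappa+\tr X),\label{eq:RvA}\\
R_{AB}&=\big(Q-2\partial_vY-2\kappa Y-(\tr X)Y-(\tr Y)X+2(XY+YX)\big)_{AB},\label{eq:RAB}
\end{align}
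\end{subequations}
where
\begin{equation}
\label{eq:Q}
Q_{AB}=Q(\gamma,\omega)_{AB}=\Ric(\gamma)_{AB}-2\nabla_{(A}\omega_{B)}-2\omega_A\omega_B .
\end{equation}
Note that $Q$ does not change when $\gamma$ is multiplied by a constant.

We call $(\gamma,X,\omega,Y)$ the \emph{state} of a section. It consists of the induced metric, the two null second fundamental forms and the normal connection. So it depends only on the section, on the vector $\partial_v$ along it, and on $g$ and $\partial g$ there. If $\partial_v$ is multiplied by a constant $c$, the state becomes $(\gamma,cX,\omega,Y/c)$.

\begin{defn}
Null data are \emph{admissible} if the quadratic form (\ref{eq:ricci}) is positive definite, that is, if
\begin{equation*}
R_{vv}>0\qquad\text{and}\qquad \Theta_{AB}:=R_{AB}-\frac{R_{vA}R_{vB}}{R_{vv}}>0 .
\end{equation*}
They are \emph{fluid data} if in addition $\Theta^\circ=0$.
\end{defn}

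Fluid data determine $\rho>0$ and $u$ on $\N$ by the tangential components of (\ref{eq:einstein}), namely
\begin{equation*}
\Theta=4\pi(\rho-p)\gamma,\qquad R_{vv}=8\pi(\rho+p)u_v^2,\qquad R_{vA}=8\pi(\rho+p)u_vu_A,
\end{equation*}
together with $u_v<0$ and $g(u,u)=-1$. Conversely, a solution with $\rho>0$ induces fluid data.

Let $\gamma_0$ be the metric of the unit sphere. For the spherically symmetric data
\begin{equation}
\label{eq:round}
\gamma=\varrho(v)^2\gamma_0,\qquad Y=y(v)\gamma_0,\qquad \omega=0,\qquad\kappa=0
\end{equation}
we find $R_{vv}=-2\varrho''/\varrho$, $R_{vA}=0$ and $\Theta=(1-2y')\gamma_0$. So they are fluid data exactly when
\begin{equation}
\label{eq:roundadm}
\varrho''<0\qquad\text{and}\qquad y'<\tfrac12 .
\end{equation}

\begin{lem}
\label{lem:formal}
Let smooth fluid data be given, and let the tensors $Z_j=(\partial_s^jg_{AB})^\circ|_{s=0}$, $j\geq2$, be prescribed on one section. Then (\ref{eq:einstein}) and (\ref{eq:euler}) have a unique solution of the form (\ref{eq:gnc}) in formal power series in $s$ along $\N$. The tensor $Z_j$ solves a linear ordinary differential equation along the generators. For the data (\ref{eq:round}) it reads
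\begin{equation}
\label{eq:Z}
\partial_vZ_j=\frac{\varrho'}{\varrho}Z_j+G_j .
\end{equation}
Here $G_j$ is a smooth function of finitely many derivatives of the data, of $p$ and of $Z_2,\dots,Z_{j-1}$, and it vanishes when $Z_2,\dots,Z_{j-1}$ vanish. All the other Taylor coefficients are smooth functions of finitely many derivatives of the data, of $p$ and of the $Z_j$.
\end{lem}

\begin{proof}
Let $E_{\alpha\beta}$ be the difference of the two sides of (\ref{eq:einstein}). Let $j\geq 2$, and suppose that the coefficients of $g$ up to order $j-1$ are known. Since $u$ is timelike and $p'<1$, the hypersurface $\N$ is not characteristic for the Euler equations. They therefore determine $(\rho,u)$ up to order $j-1$. We have
\begin{equation*}
R_{ss}=-\tfrac12\gamma^{AB}\partial_s^2g_{AB}+\cdots,\qquad R_{sA}=\tfrac12\partial_s^2g_{vA}+\cdots,\qquad R_{sv}=\tfrac12\partial_s^2g_{vv}+\cdots,
\end{equation*}
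where in the omitted terms $\partial_s^2g$ occurs only with a factor $O(s)$. Hence the equations $E_{s\alpha}=0$ at order $j-2$ give all the coefficients of $g$ of order $j$, except for $Z_j$.

In $R_{AB}$ too, $\partial_s^2g$ occurs only with a factor $O(s)$, and $\partial_s^2g_{AB}$ enters through $-\frac12g^{ss}\partial_s^2g_{AB}$ with $g^{ss}=2\kappa s+O(s^2)$. The dependence on $\partial_sg_{AB}$ at $s=0$ is displayed in (\ref{eq:RAB}). So the trace free part of $E_{AB}=0$ at order $j-1$ is a linear ordinary differential equation for $Z_j$, and it takes the form (\ref{eq:Z}) for the data (\ref{eq:round}). If in that case $Z_2,\dots,Z_{j-1}$ vanish, then $G_j$ is a trace free tensor invariant under rotations, and so it is zero.

It remains to check the equations which were not used. They hold at $s=0$, because the data are fluid data. Suppose that $E=s^jE'+O(s^{j+1})$ with $j\geq1$. The Bianchi identity and (\ref{eq:euler}) give $\nabla^\alpha(E_{\alpha\beta}-\frac12g^{\mu\nu}E_{\mu\nu}g_{\alpha\beta})=0$. The coefficient of $s^{j-1}$ in this identity yields $E'_{vv}=E'_{vA}=\gamma^{AB}E'_{AB}=0$. Hence $E'=0$.
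\end{proof}

\section{The Kerr horizon and its properties}
\label{sec:kerr}

In the units (\ref{eq:units}) the Kerr horizon is generated by the Killing field $L=\partial_{\bar v}+\frac{a}{1+a^2}\partial_\phi$. We use the sections $\bar v=\text{const}$ and the parameter $v=\bar v$. Then the null data do not depend on $v$, and
\begin{equation*}
X=0,\qquad \kappa=\frac{1-a^2}{2(1+a^2)},\qquad \omega_A=\Gamma^{\bar v}_{A\mu}L^\mu,\qquad Y_{AB}=-\Gamma^{\bar v}_{AB}.
\end{equation*}
Since $\nabla\bar v=q^{-1}\big(a^2\sin^2\theta\,\partial_{\bar v}+(r^2+a^2)\partial_r+a\partial_\phi\big)$, we obtain from (\ref{eq:kerr}) the state
\begin{equation}
\label{eq:kerrstate}
\big((1+a^2)\gamma_a,\ 0,\ df_a+\zeta_a,\ Y_a\big).
\end{equation}
Here $q=1+a^2\cos^2\theta$, $f_a=\frac12\log q$, and
\begin{align*}
\gamma_a&=\frac{q}{1+a^2}\,d\theta^2+\frac{1+a^2}{q}\sin^2\theta\,d\phi^2,\\
\zeta_a&=-\frac1{2q}\big((1+a^2)\partial_r\bar g_{\bar v\phi}+a\,\partial_r\bar g_{\phi\phi}\big)\big|_{r=1}\,d\phi,\\
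Y_a&=\frac{1+a^2}{q}\big(d\theta^2+2c_1\sin\theta\,d\theta\,d\phi+c_2\sin^2\theta\,d\phi^2\big),
\end{align*}
with
\begin{equation*}
c_1=-\frac{a^3\sin^2\theta\cos\theta}{q},\qquad c_2=1-\frac{Ma^2\sin^2\theta\,(1-a^2\cos^2\theta)}{q^2}.
\end{equation*}
All the metrics $\gamma_a$ have the area form of the unit sphere, and $f_0=0$, $\zeta_0=0$. On the equator $\zeta_a=-\frac12a(3+a^2)\,d\phi$. Hence the tensor $P=d\theta^2+\cos^2\theta\sin^2\theta\,d\phi^2$, which degenerates only there, satisfies
\begin{equation}
\label{eq:Pzeta}
P+\zeta_1\otimes\zeta_1\geq c\,\gamma_0 .
\end{equation}
Here and below $c$ and $C$ denote positive constants.

For $a=1$ the tensor $Q$ of the Kerr horizon vanishes. We make it positive by decreasing $a$ and, independently, the rotational part of $\omega$. Put
\begin{equation*}
\omega_{a,b}=df_a+b\,\zeta_a,\qquad Q_{a,b}=Q(\gamma_a,\omega_{a,b}),\qquad 0\leq a,b\leq1 .
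\end{equation*}

\begin{lem}
\label{lem:Q}
We have $Q_{1,1}=0$, $Q_{a,b}>0$ for $a<1$, and
\begin{equation}
\label{eq:Qab}
Q_{a,b}\geq c\,(1-a)P+2(1-b^2)\,\zeta_a\otimes\zeta_a .
\end{equation}
\end{lem}

\begin{proof}
In vacuum (\ref{eq:RAB}) gives $Q_{a,1}=2\kappa Y_a$. The terms of (\ref{eq:Q}) which are linear in $\zeta_a$ have only a $\theta\phi$ component, and the other terms are diagonal. Therefore
\begin{equation*}
Q_{a,b}=\frac{1-a^2}{q}\big(d\theta^2+2bc_1\sin\theta\,d\theta\,d\phi+c_2\sin^2\theta\,d\phi^2\big)+2(1-b^2)\,\zeta_a\otimes\zeta_a .
\end{equation*}
Since $M\leq1$, we have $c_2\geq\cos^2\theta$, $c_2\geq1-a^2$ and
\begin{equation*}
c_2\geq\frac{q^2-1+a^2\cos^2\theta}{q^2}\geq\frac{3a^2\cos^2\theta}{q^2}\geq3c_1^2 .
\end{equation*}
So the bracket is at least $(1-3^{-1/2})(d\theta^2+c_2\sin^2\theta\,d\phi^2)$, and the assertions follow.
\end{proof}

\section{The outer layer}
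\label{sec:layer}

Let $S_1=\{t=0,\ r=r_+\}$ in the Kerr spacetime with $a=a_*$. The geodesics which start on $S_1$ normally to $\{t=0\}$ rule an analytic timelike hypersurface $\mathcal{S}$ near $S_1$. We use Gaussian coordinates $(\tau,x,\theta^A)$ based on $\mathcal{S}$, where $\tau$ is the proper time of these geodesics counted from $S_1$, and $x$ is the signed distance from $\mathcal{S}$. The sign is chosen so that $-L$ points into $x>0$. This side will be the interior of the body.

\begin{prop}
\label{prop:layer}
In a neighbourhood of $S_1$ there is an analytic solution $U_*=(g_*,w^N,u)$ of the Einstein--Euler system such that $u=\partial_\tau$ on $\mathcal{S}$, $w$ is $x^{k+1}$ times a positive function, and $g_*-\bar g=O(x^{k+1})$.
\end{prop}

\begin{proof}
For small $\rho=w^N$ the Euler equations follow from
\begin{equation}
\label{eq:eulerw}
u^\alpha\partial_\alpha w+\frac{1+\Pi(w^2)}{N}\,w\,\nabla_\alpha u^\alpha=0,\qquad
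u^\alpha\nabla_\alpha u^\beta+\beta(w)(g^{\alpha\beta}+u^\alpha u^\beta)\partial_\alpha w=0,
\end{equation}
where
\begin{equation*}
\beta(w)=\frac{N\Pi(w^2)+2w^2\Pi'(w^2)}{w\,(1+\Pi(w^2))}
\end{equation*}
is analytic and $\beta(0)=0$. We use these formulas for both signs of $w$. We eliminate $u^\tau$ by the normalization, and we solve the reduced system with $\hat g=\bar g$ under the conditions
\begin{equation*}
g=\bar g,\quad\partial_xg=\partial_x\bar g\quad\text{on }x=0,\qquad\qquad w=x^{k+1},\quad u^x=u^A=0\quad\text{on }\tau=0 .
\end{equation*}
Let $V$ consist of $g-\bar g$ and its first derivatives, and let $W=(w-x^{k+1},u^x,u^A)$. Since $\bar g^{xx}=1$, the reduced Einstein equations form a first order system which can be solved for $\partial_xV$, and they contain no derivatives of $W$. The system (\ref{eq:eulerw}) contains no derivatives of $V$. At a point of $S_1$ we have $w=0$ and $u=\partial_\tau$, so the coefficient of $\partial_\tau W$ in it is the identity and that of $\partial_xW$ is zero. Lemma \ref{lem:goursat} in the Appendix now gives an analytic solution near each point of $S_1$, and these solutions fit together by uniqueness.

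Along the flow lines $w$ satisfies a linear homogeneous equation. So $w=0$ on the flow lines through $S_1$, and by (\ref{eq:eulerw}) these are geodesics of $g_*$. The curves which rule $\mathcal{S}$ are geodesics of $g_*$ with the same initial values, because $g_*$ and $\bar g$ agree to first order on $\mathcal{S}$. Hence $u=\partial_\tau$ on $\mathcal{S}$. The flow thus preserves $\mathcal{S}$, and $w$ has the asserted form.

On $\mathcal{S}$ we have $F=0$. The constraint equations hold there, since they hold for $\bar g$ and $\rho=p=0$. By Proposition \ref{prop:std}(c) and the Cauchy--Kovalevskaya theorem, $F=0$ everywhere. Finally, the source of the reduced Einstein equations is $O(x^{k+1})$. Differentiating them repeatedly with respect to $x$ at $x=0$ gives $g_*-\bar g=O(x^{k+1})$.
\end{proof}

We take $U_*$ for $x\geq0$ and the Kerr metric for $x\leq0$. This is a solution of class $C^k$.

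\section{The construction of the null data}
\label{sec:data}

The generators of the Kerr horizon, continued from $S_1$ to the past as geodesics of $g_*$, form a null hypersurface in the region $x>0$. We give them an affine parameter $v$ such that $v=3$ and $\partial_v=\nu^{-1}L$ on $S_1$, with a constant $\nu>0$ to be chosen. Then $U_*$ induces null data, which we call the \emph{outer data}. They are smooth up to $v=3$, and they are fluid data for $v<3$ close to $3$. By (\ref{eq:kerrstate}) their state at $v=3$ is
\begin{equation}
\label{eq:target}
\big((1+a_*^2)\gamma_{a_*},\ 0,\ \omega_{a_*,1},\ \nu Y_{a_*}\big).
\end{equation}

\begin{thm}
\label{thm:data}
For a suitable $\nu$ there are smooth fluid data on $(0,3)\times\Sp$ which coincide with the outer data near $v=3$, and which for $v\leq\frac18$ have the form (\ref{eq:round}) with
\begin{equation}
\label{eq:selfsim}
\varrho=v^{3/4},\qquad y=\tfrac14v .
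\end{equation}
\end{thm}

The proof is divided into four steps:
\begin{enumerate}
\item[{\bf 1.}] Admissible data which end in the state (\ref{eq:target});
\item[{\bf 2.}] Admissible data on the whole interval;
\item[{\bf 3.}] Passage to fluid data, with a small error in $Y$;
\item[{\bf 4.}] Removal of the error.
\end{enumerate}

\medskip
\noindent\textbf{Step 1.}
Let $2\leq v\leq3$ and $z=3-v$. With small constants $\eta>0$ and $0<\delta\leq\eta^2$ we put
\begin{equation*}
a=a_*(1-\eta\delta z^2),\qquad b=1-\delta\big(2z-\tfrac32z^2\big)
\end{equation*}
and
\begin{equation*}
\gamma=(1+a_*^2)\,e^{-\delta z^2/2}\gamma_a,\qquad \omega=\omega_{a,b},\qquad\kappa=\delta zf_a .
\end{equation*}
The area form of $\gamma_a$ does not depend on $a$. Hence $\tr X=\delta z$ and $X^\circ=O(\eta\delta z)$, and at $v=3$ the first three entries of (\ref{eq:target}) are attained. The function $\kappa$ is chosen so that $d\kappa$ cancels the term $(\tr X)\,df_a$ in (\ref{eq:RvA}). With $\zeta=\zeta_{a_*}$ we get
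\begin{equation*}
R_{vv}=\delta+O(\delta^2),\qquad R_{vA}=\delta(2-3z)\zeta_A+\delta z\zeta_A+O(\eta\delta)=2\delta(1-z)\zeta_A+O(\eta\delta).
\end{equation*}
So the tensor $J_{AB}=R_{vA}R_{vB}/R_{vv}$ satisfies
\begin{equation}
\label{eq:J}
0\leq J\leq\delta\big(5(1-z)^2\,\zeta\otimes\zeta+C\eta^2\gamma_0\big).
\end{equation}

By (\ref{eq:RAB}), the equation $\Theta=0$ is a linear ordinary differential equation for $Y$, of the form
\begin{equation}
\label{eq:Yode}
2\partial_vY+O(\delta)Y=Q_{a,b}-J .
\end{equation}
Let $Y^0$ be its solution with $Y^0(2)=0$. We claim that $Y^0(3)>0$. If $a_*<1$, then $2Y^0(3)=Q_{a_*,1}+O(\delta)$, and the claim follows from Lemma \ref{lem:Q}. If $a_*=1$, then $Q_{a,b}$, $J$ and $Y^0$ are $O(\delta)$. We use (\ref{eq:Qab}), (\ref{eq:J}) and
\begin{equation}
\label{eq:integrals}
\int_0^14\big(2z-\tfrac32z^2\big)dz=2>\frac53=\int_0^15(1-z)^2dz .
\end{equation}
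They give
\begin{equation*}
2Y^0(3)=\int_2^3(Q_{a,b}-J)\,dv+O(\delta^2)\geq\delta\big(\tfrac13\,\zeta\otimes\zeta+c\eta P-C\eta^2\gamma_0\big).
\end{equation*}
By (\ref{eq:Pzeta}) this is at least $c\eta\delta\gamma_0$ when $\eta$ is small.

Let $H$ solve the homogeneous equation (\ref{eq:Yode}) with $H(3)=Y^0(3)-\nu Y_{a_*}$, and take $\nu=\delta^2$. Then $H(v)=H(3)+O(\delta|H(3)|)$. So $H>0$ on $[2,3]$ in both cases, once $\eta$ is small. We fix $\eta$ and $\delta$, and we put
\begin{equation*}
Y=Y^0-(v-2)H .
\end{equation*}
Then $\Theta=2H$. Thus the data are admissible on the closed interval $[2,3]$, they end in the state (\ref{eq:target}), and at $v=2$ they have $a<1$, $\tr X>0$ and $Y=0$.

\medskip
\noindent\textbf{Step 2.}
On $(0,\frac12]$ we take the data (\ref{eq:round}) with $\varrho=v^{3/4}$ and with a function $y$ such that $y=\frac14v$ for $v\leq\frac13$, $y'<\frac12$ and $y(\frac12)=0$. They are fluid data by (\ref{eq:roundadm}).

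On $[\frac12,2]$ we take
\begin{equation*}
\gamma=e^{A(v)}\gamma_{a(v)},\qquad \omega=\omega_{a(v),b(2)},\qquad Y=0,\qquad \kappa=\text{const},
\end{equation*}
where $A'>0$, $0\leq a(v)<1$, and the states agree with the given ones at both ends. This is possible because the area at $v=\frac12$ is smaller than at $v=2$. Here $R_{AB}=Q_{AB}$ is positive by Lemma \ref{lem:Q}, $R_{vA}$ does not depend on $\kappa$, and $R_{vv}-\kappa A'$ does not depend on $\kappa$. So these data are admissible if $\kappa$ is large.

At $v=3-\varepsilon$ the state of Step 1 differs from that of the outer data by $O(\varepsilon)$, with all angular derivatives. We remove this difference by changing the data of Step 1 for $v\geq\frac52$ by $O(\varepsilon)$ in $C^2$. For small $\varepsilon$ they remain admissible. On $[3-\varepsilon,3)$ we take the outer data.

We now have piecewise smooth admissible data with a continuous state. Near each of the three junctions we mollify them in $v$, and we return to the original data by a fixed cutoff function. The expressions (\ref{eq:ricci}) are affine in $\partial_v^2\gamma$, $\partial_v\omega$, $\partial_vY$, $\kappa$ and $\partial_A\kappa$, with coefficients which depend only on the state and its angular derivatives. Hence near a junction the form (\ref{eq:ricci}) of the mollified data differs from the mollified form by a quantity which tends to zero uniformly. An average of uniformly positive forms is uniformly positive. We thus obtain smooth admissible data on $(0,3)$, for which $\Theta^\circ$ has compact support in $(\frac13,3)\times\Sp$.

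\medskip
\noindent\textbf{Step 3.}
We have $\gamma_0=\sum_{i=1}^3dx^i\otimes dx^i$, where the $x^i$ are the Cartesian coordinates restricted to $\Sp$. Applying the square root of a positive tensor $T$, taken with respect to $\gamma_0$, to the forms $dx^i$, we obtain a decomposition
\begin{equation}
\label{eq:squares}
T=\sum_{i=1}^3\xi_i\otimes\xi_i
\end{equation}
which depends smoothly on $T$.

Choose $\psi\in C_0^\infty(\frac13,3)$ with $0\leq\psi\leq1$ and $\psi=1$ near the support of $\Theta^\circ$. Choose $c$ so that $\Theta-c\gamma>0$ near the support of $\psi$, and decompose this tensor by (\ref{eq:squares}). Then
\begin{equation*}
\Theta=\psi^2\sum_i\xi_i\otimes\xi_i+m\gamma
\end{equation*}
with a smooth function $m>0$. We keep $\gamma$ and $\kappa$, and we replace $\omega$ by
\begin{equation*}
\omega^n=\omega+\psi\sqrt{2R_{vv}}\,\sum_{i=1}^3\frac{\sin(inv)}{in}\,\xi_i .
\end{equation*}
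This leaves $R_{vv}$ unchanged and changes $Q$ by $O(1/n)$. To $R_{vA}$ it adds
\begin{equation*}
\psi\sqrt{2R_{vv}}\sum_i\cos(inv)\,(\xi_i)_A+O(1/n).
\end{equation*}
So the tensor $J$ increases by $\psi^2\sum\xi_i\otimes\xi_i$, up to $O(1/n)$ and terms which oscillate in $nv$ with mean zero.

Define $Y^n$ by the linear ordinary differential equation $\Theta=m\gamma$ for the new data, with $Y^n=Y$ near $v=3$. The new data are fluid data. The difference $Y^n-Y$ solves a linear equation whose coefficients do not depend on $n$, and whose source consists of the errors just named. An integration by parts shows that $Y^n-Y=O(1/n)$ on $[\frac18,3)$, with all angular derivatives. On $[\frac18,\frac13]$ the source is zero, so there the same bound holds for all derivatives.

\medskip
\noindent\textbf{Step 4.}
We modify the data for $v\leq\frac14$. Take nonzero functions $\chi_1,\chi_2,\chi_3\in C_0^\infty(\frac18,\frac14)$ with disjoint supports and with $\int v^{-3/4}\chi_i\,dv=0$. Put $\omega=\sum\chi_i(v)\vartheta_i$, where the $\vartheta_i$ are one--forms on $\Sp$. In this region $R_{vv}=\frac38v^{-2}$, and the equation $\Theta^\circ=0$ reads
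\begin{equation*}
2\partial_v\big(v^{-3/4}Y^\circ\big)=-v^{-3/4}\sum_i\Big\{2\chi_i(\nabla\vartheta_i)^\circ+\Big(2\chi_i^2+\tfrac83\big(v\chi_i'+\tfrac32\chi_i\big)^2\Big)(\vartheta_i\otimes\vartheta_i)^\circ\Big\}.
\end{equation*}
We solve it with $Y^\circ=0$ for $v\leq\frac18$. The linear terms integrate to zero, and so
\begin{equation*}
Y^\circ(\tfrac14)=-\sum_iC_i\,(\vartheta_i\otimes\vartheta_i)^\circ
\end{equation*}
with positive constants $C_i$. By (\ref{eq:squares}) we can choose, for large $n$,
\begin{equation*}
\sum_iC_i\,\vartheta_i\otimes\vartheta_i=n^{-1/2}\gamma_0-(Y^n)^\circ(\tfrac14),
\end{equation*}
and then $\vartheta_i=O(n^{-1/4})$ with all derivatives. Now $Y^\circ=(Y^n)^\circ$ near $v=\frac14$. For the trace of $Y$ we interpolate between (\ref{eq:selfsim}) and $\tr Y^n$ by a fixed cutoff function. The resulting data are smooth and satisfy $\Theta^\circ=0$. On $[\frac18,\frac14]$ we have $\Theta\to\frac12\gamma_0$ uniformly as $n\to\infty$. For large $n$ they are therefore fluid data, and Theorem \ref{thm:data} is proved. \hfill$\square$

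\section{Proof of the main result}
\label{sec:proof}

We apply Lemma \ref{lem:formal} to the data of Theorem \ref{thm:data}, with the values of $Z_j$ taken from $U_*$ on a section near $v=3$. By uniqueness the formal solution is the Taylor series of $U_*$ near $v=3$.

\subsection{The core}
For $\lambda>0$ we pull the formal solution back by $(v,s)\mapsto(\lambda v,\lambda^{1/2}s)$ and divide the metric by $\lambda^{3/2}$. This preserves the form (\ref{eq:gnc}) and the data (\ref{eq:selfsim}). It replaces $p$ by $p_{\lambda^{3/2}}$, and $Z_j$ by
\begin{equation*}
Z_j^\lambda(v)=\lambda^{(j-3)/2}Z_j(\lambda v).
\end{equation*}

\begin{lem}
\label{lem:decay}
For every $j\geq2$ we have $Z_j^\lambda\to0$ in $C^\infty_{\rm loc}((0,\infty)\times\Sp)$ as $\lambda\to0$.
\end{lem}

\begin{proof}
Suppose that this holds for the indices below $j$. By Lemma \ref{lem:formal} and Assumptions \ref{ass:eos}, the source $G_j^\lambda$ of the rescaled equation (\ref{eq:Z}) then tends to zero in $C^\infty_{\rm loc}$. The function $z_j(\lambda)=Z_j^\lambda(1)$ satisfies
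\begin{equation*}
\lambda\frac{dz_j}{d\lambda}=\Big(\frac j2-\frac34\Big)z_j+G_j^\lambda(1),\qquad 0<\lambda<\tfrac18 .
\end{equation*}
Since $\frac j2-\frac34>0$, variation of constants shows that $z_j\to0$ in $C^\infty(\Sp)$ as $\lambda\to0$. The rescaled equation (\ref{eq:Z}) gives the assertion.
\end{proof}

Let $U_F$ be the flat Friedmann solution with $p=\sigma^2\rho$, and let $o$ be one of its points. The future light cone of $o$ carries fluid data (\ref{eq:round}) with $\varrho(0)=y(0)=0$, and we normalize its affine parameter by $\varrho'(0)=2$. Since $2>1>\frac34$ and $\frac14<\frac12$, there are functions $\varrho$ and $y$ on $(0,\infty)$ which satisfy (\ref{eq:roundadm}), agree with those of the cone on a small interval $(0,2v_0]$, and are given by (\ref{eq:selfsim}) for $v\geq1$.

In the rescaled picture we replace the data for $v\leq1$ by these, and we continue the formal solution to $v<1$ by Lemma \ref{lem:formal}. It is unchanged for $v\geq1$. By Lemma \ref{lem:decay} and induction on $j$, the tensors $Z_j$ of the new solution also tend to zero in $C^\infty_{\rm loc}$. The tensors $Z_j$ of $U_F$ vanish by symmetry. Hence, as $\lambda\to0$, all derivatives of the formal solution on the sphere $S_0=\{v=v_0\}$ converge to those of $U_F$, written in Gaussian null coordinates.

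\subsection{The centre}
The sphere $S_0$ bounds a closed ball $B$ in a homogeneous slice $\Sigma_F$ of $U_F$. Let $\mathcal{C}$ be the compact solid cone with vertex $o$ and base $B$. By Borel's lemma there are metrics $\hat g_\lambda$ on the Friedmann spacetime which have the derivatives of the formal metric on $S_0$. By the open mapping theorem for Fr\'echet spaces they can be chosen so that $\hat g_\lambda\to g_F$ in $C^\infty$ along a sequence $\lambda\to0$.

On $\Sigma_F$ we take the Cauchy data of $\hat g_\lambda$, and we define $(\rho,u)$ by the constraint equations. This is possible for small $\lambda$, because the map from $(\rho,u)$ to the energy and momentum densities is a local diffeomorphism at a fluid at rest with $\rho>0$. We solve the reduced system with background $\hat g_\lambda$. By Proposition \ref{prop:std} we obtain a solution $U_1$ of (\ref{eq:einstein}) and (\ref{eq:euler}) on a fixed neighbourhood of $\mathcal{C}$, and it converges to $U_F$. In particular, for small $\lambda$ the past domain of dependence $D^-(B)$ with respect to $g_1$ is a compact subset of this neighbourhood.

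The formal solution satisfies the constraints and the same reduced system to infinite order at the points of $S_0$. So its Cauchy data agree with those of $U_1$ to infinite order there. As $\Sigma_F$ is not characteristic, all derivatives of $U_1$ and of the formal solution agree on $S_0$. We now fix $\lambda$ and undo the scaling.

\subsection{The exact solution}
From now on $\N$ denotes the part of the null hypersurface between $S_0$ and $S_1$. Let $U_2$ be a Borel sum of the formal solution which equals $U_*$ near $S_1$. Near $S_0$ we put
\begin{equation*}
U_0=U_1+\chi\,(U_2-U_1),
\end{equation*}
where $\chi$ is homogeneous of degree zero in $(v-v_0,s)$ and smooth away from $S_0$, vanishes in the past of $\Sigma_F$, and equals one near $\N\setminus S_0$. This is smooth, since $U_2-U_1$ vanishes to infinite order on $S_0$. We continue $U_0$ by $U_1$ near $D^-(B)$, by $U_2$ near $\N$, and by the Kerr metric outside $\mathcal{S}$.

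There is a function $t$ with timelike gradient near $D^-(B)\cup\N$ which is the Friedmann time, up to an additive constant, near $D^-(B)$, and which is the function of Section \ref{sec:main} near $S_1$. Indeed, we may choose $t$ increasing along the generators, and the values of $\partial_st$ which make the gradient timelike then form a half line. Let $t_0$ be its value on $B$. Choose $t_1<0$ so that $U_0=U_*$ near $\N\cap\{2t_1\leq t<0\}$. Then choose $t_2\in(\frac13t_1,0)$ so that the region between $\N$ and $\mathcal{S}$ with $2t_2\leq t\leq0$ lies in the domain of $U_*$. We keep the Kerr part for $t\geq2t_2$.

We embed all this in $\R\times\R^3$, with $t$ as the first coordinate and so that the level sets of $t$ in $\N$ become round spheres. By interpolating lapse, shift, spatial metric, density and velocity, we extend $U_0$ to $\{t\leq0\}$ in such a way that $\nabla t$ is timelike and the speed of light is bounded. For $t\leq t_1$ we take the extension smooth, with $\rho>0$, and constant outside a compact set.

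Let $\K$ be the union of $D^-(B)$ and of the solid region enclosed by $B$, $\N$ and $\{t=0\}$. It is compact. We write $\partial\K$ for its boundary in $\{t\leq0\}$. Since $\N$ is null, no future directed causal curve leaves $\K$ before $t=0$.

For $t\leq t_1$ we consider the reduced system with background $g_0$, and we put $e=\mathcal{P}(U_0)$. By construction $e$ vanishes to infinite order on $\partial\K$, and it vanishes near $\partial\K\cap\{t\geq2t_1\}$. Let $\chi_\varepsilon$ be a cutoff function which is one within distance $\varepsilon$ of $\K$ and zero beyond distance $3\varepsilon$, with $|\partial^j\chi_\varepsilon|\leq C_j\varepsilon^{-j}$. Put
\begin{equation*}
e_\varepsilon=e\quad\text{on }\K,\qquad e_\varepsilon=(1-\chi_\varepsilon)\,e\quad\text{outside }\K .
\end{equation*}
Then $e_\varepsilon$ is smooth, $e_\varepsilon\to e$ in $C^\infty$, and $e_\varepsilon=e$ near $t=t_1$ for small $\varepsilon$. We solve $\mathcal{P}(U)=e_\varepsilon$ towards the past, with the Cauchy data of $U_0$ at $t=t_1$. By Proposition \ref{prop:std}(b), for small $\varepsilon$ the solution exists down to a time below $\K$. By Proposition \ref{prop:std}(a) it equals $U_0$ on $\K$ and near $t=t_1$. We continue it by $U_0$ for $t\geq t_1$.

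The vector $F$ vanishes on $\K$ and near $t=t_1$. It satisfies a linear homogeneous wave equation within distance $\varepsilon$ of $\K$. If a point is close enough to $\K$, its causal future up to the time $t_1$ stays within this distance, because a limit of causal curves is causal. So $F=0$ near $\K$. We conclude that $U$ solves (\ref{eq:einstein}) and (\ref{eq:euler}) on
\begin{equation*}
\big(\mathcal{W}\cup\{2t_2\leq t\leq0\}\big)\setminus\operatorname{int}\K,
\end{equation*}
where $\mathcal{W}$ is a neighbourhood of $\K$.

\subsection{The initial hypersurface}
We first show that the points outside $\K$ and near it are visible from infinity. Near $\N$ we have $g_{vv}=O(s)$, $g_{ss}=O(s)$ and $g_{vs}=1+O(s)$. So the curves $s=s_0e^{-Cv}$, $\theta^A=\text{const}$, are timelike for a large $C$ and all small $s_0>0$. They reach $t=0$ outside $\K$, that is, in the Kerr region $r>r_+$. A point with $t<t_0$ outside $D^-(B)$ lies on a causal curve which reaches $t=t_0$ outside $B$. If the point is near $\K$, then this curve arrives near $S_0$, and we continue it by one of the curves above. Hence, after shrinking $\mathcal{W}$ and moving $t_2$ closer to zero, all points of $\mathcal{W}\cup\{t_2\leq t\leq0\}$ outside $\K$ are visible from infinity.

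Let $\K_\mu$ be the causal future of the closed $\mu$--neighbourhood of $\K$ with respect to the metric $g-\mu\,dt^2$, whose light cones are wider than those of $g$. As $\mu\to0$ these sets shrink to $\K$. We fix $\mu$ so that $\K_\mu$ lies in $\mathcal{W}$ and does not meet $\mathcal{S}\cap\{t=t_2\}$. The past boundary of $\K_\mu\cup\{t\geq t_2\}$ is achronal for the wider cones. In coordinates which are constant along a smooth timelike vector field, it is the graph of a Lipschitz function on $\R^3$, and this function equals $t_2$ outside a compact set. Its gradient lies, with a uniform margin, in the convex set of gradients which are spacelike for $g$. A small mollification therefore gives a smooth spacelike graph $\Sigma$ which lies strictly below $\K$ and coincides with $\{t=t_2\}$ near $\mathcal{S}$ and outside it.

Let $\mathcal{M}$ consist of the points with $t\leq0$ on or above $\Sigma$ which are not interior to $\K$, together with the Kerr region $\{t\geq0,\ r\geq r_+\}$. Let $\mathcal{H}$ consist of $\partial\K$ and of $\{t\geq0,\ r=r_+\}$. A past inextendible causal curve in that Kerr region reaches $t=0$. For $t\leq0$ it cannot enter the interior of $\K$, and it reaches $\Sigma$ because the speed of light is bounded. This gives (a). Properties (b) and (c) hold by construction and by Proposition \ref{prop:layer}. We have shown that $\mathcal{M}\setminus\mathcal{H}$ is visible from infinity, while a future directed causal curve in $\mathcal{M}$ cannot leave $\mathcal{H}$. This gives (d), and Theorem \ref{thm:main} is proved. \hfill$\square$

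\section{Appendix}
\label{sec:appendix}

The following lemma belongs to the classical theory of the analytic Goursat problem, see \cite{Ga}. We include a proof by majorants.

\begin{lem}
\label{lem:goursat}
Consider, for vector valued functions $V$ and $W$ of $(\tau,x,\theta^1,\theta^2)$, the problem
\begin{align*}
\partial_xV&=A^0\partial_\tau V+A^1\partial_1V+A^2\partial_2V+f,& V|_{x=0}&=0,\\
\partial_\tau W&=B^0\partial_xW+B^1\partial_1W+B^2\partial_2W+h,& W|_{\tau=0}&=0 .
\end{align*}
Assume that the coefficients are analytic functions of $(\tau,x,\theta,V,W)$ near the origin, and that $B^0$ vanishes at the origin. Then there is a unique analytic solution near the origin.
\end{lem}

\begin{proof}
Suppose that the terms of degree less than $d$ are known. The first equation determines the terms of degree $d$ of $V$ in increasing powers of $x$. Since $B^0(0)=0$, the second one determines those of $W$ in increasing powers of $\tau$. So there is a unique formal solution. Each of its coefficients is a polynomial, with nonnegative coefficients, in the earlier ones and in the Taylor coefficients of the system. It therefore suffices to find a convergent supersolution of a majorant system.

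Let $n$ be the total number of unknowns. We majorize each of them by one function $\Phi(\xi)$, where $\xi=\ell^2x+\ell\tau+\theta^1+\theta^2$ and $\ell\geq1$. There are constants $m$ and $R$, independent of $\ell$, such that all entries of the coefficients are then majorized by
\begin{equation*}
E=\frac{m}{1-(\xi+n\Phi)/R},
\end{equation*}
and those of $B^0$ by $E-m$. Writing $\gg$ for majorization, we need
\begin{equation}
\label{eq:major}
\ell^2\Phi'\gg n(\ell+2)E\Phi'+E,\qquad \ell\Phi'\gg n\ell^2(E-m)\Phi'+2nE\Phi'+E .
\end{equation}
Choose $\ell$ so that $\ell^2\geq nm(\ell+2)+1$ and $\ell\geq2nm+1$. The problem
\begin{equation*}
\Phi'=n(\ell^2+2)(E-m)\Phi'+E,\qquad\Phi(0)=0,
\end{equation*}
has an analytic solution with nonnegative Taylor coefficients, because $E-m$ vanishes at the origin. This solution satisfies (\ref{eq:major}).
\end{proof}

\end{document}
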